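# Simplicial volume and bounded classes under nonpositive curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(X,g_0)$ be a closed $n$-manifold of nonpositive sectional curvature. We bound its simplicial volume from below by a dimensional constant times the integral of a pointwise invariant of the curvature tensor. It follows that $|\chi(X)|\le C_n\|X\|$. This proves, for nonpositively curved manifolds of every dimension, Gromov's conjecture that zero simplicial volume forces zero Euler characteristic. It also follows that $\|X\|>0$ if $g_0$ is Einstein and not flat, or Kähler with negative Ricci curvature at one point. The proof uses natural maps built from Dirac operators. By a separate argument we prove Dupont's conjecture that every continuous cohomology class of a connected semisimple Lie group with finite centre is bounded.

## 1. Introduction

Let $Y$ and $X$ be closed, connected, oriented $n$-manifolds. If $X$ is hyperbolic, a map $Y\to X$ of large degree forces $Y$ to have large volume.

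**Theorem 1.1** [BCG]. *If $(X,g_0)$ is hyperbolic and $\mathrm{Ric}_g\ge-(n-1)g$, then every continuous map $f:Y\to X$ satisfies $\mathrm{vol}_g(Y)\ge|\deg f|\,\mathrm{vol}_{g_0}(X)$.*

Bessières, Besson, Courtois and Gallot [BBCG] showed that, in degree one and for $n\ge3$, almost equality forces $Y$ to be diffeomorphic to $X$. For other targets, the first question is whether an inequality $\mathrm{vol}_g(Y)\ge c\,|\deg f|$ holds with some $c>0$. By [Gr1] and [Ga], it does exactly when the simplicial volume $\|X\|$ is positive. Two conjectures of Gromov predict when this happens.

* **(G1)** A closed manifold with nonpositive sectional curvature and negative Ricci curvature has $\|X\|>0$ (see [Sa], [CW1]).
* **(G2)** A closed aspherical manifold with $\chi(X)\ne0$ has $\|X\|>0$ [Gr2].

Positivity is classical in negative curvature [Gr1]. For locally symmetric spaces of noncompact type it is due to Lafont and Schmidt [LS], building on [CF], and to Bucher-Karlsson [Bu]. Connell and Wang proved it under a curvature condition involving about three quarters of all directions [CW1], and when the curvature is negative at one point [CW2]. Nonpositively curved four-manifolds are treated in [CRW] and [KW].

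We give a lower bound for $\|X\|$ that holds for every nonpositively curved metric. Suppose $K_{g_0}\le0$, and for $x\in X$ put
$$\kappa(x)=\frac1{n(n-1)}\inf\sum_{i\ne j}|K(e_i,e_j)|\,\sigma_i\sigma_j .$$
The infimum is over orthonormal bases $(e_i)$ of $T_xX$ and positive numbers $\sigma_i$ with $\sigma_1\cdots\sigma_n=1$.

**Theorem 1.2.** *For every $n\ge2$ there is $c_n>0$ such that every closed $n$-manifold $(X,g_0)$ of nonpositive sectional curvature satisfies*
$$\|X\|\ \ge\ c_n\int_X\kappa^{n/2}.$$

**Corollary 1.3.** *Every closed nonpositively curved $n$-manifold satisfies $|\chi(X)|\le C_n\|X\|$. In particular, (G2) holds for these manifolds.*

**Corollary 1.4.** *Let $(X,g_0)$ be closed and nonpositively curved. Then $\|X\|>0$ if one of the following holds at a single point.*

1. *The eigenvalues of $-\mathrm{Ric}$ are positive and their ratios are less than $\frac{n+1}{n-1}$.*
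2. *The metric is Kähler near the point and $\mathrm{Ric}<0$.*
3. *Every operator $R(\cdot,v)v$ with $v\neq0$ has rank at least $n/2$.*

Thus (G1) holds in all dimensions for Einstein metrics and for Kähler metrics. If $\mathrm{Ric}_{g_0}=-(n-1)g_0$, the weighted arithmetic-geometric inequality gives $\kappa\equiv1$, so $\|X\|\ge c_n\mathrm{vol}_{g_0}(X)$.

We do not prove (G1) in full, because negative Ricci curvature does not imply $\kappa>0$. A counterexample would have to contain, at every point, the large family of flat planes described in Lemma 2.1.

Theorem 1.2 is deduced from the following degree theorem.

**Theorem 1.5.** *If $K_{g_0}\le0$ and $\mathrm{Scal}_g\ge-n(n-1)$, then every continuous map $f:Y\to X$ satisfies*
$$\mathrm{vol}_g(Y)\ \ge\ |\deg f|\int_X\kappa^{n/2}.$$

For hyperbolic $g_0$ this is the inequality conjectured by Schoen (see [Mc]). What matters here is that $g_0$ is any nonpositively curved metric and that $\kappa$ may vanish on most of $X$. An upper bound for simplicial volume in terms of scalar curvature, complementary to Theorem 1.2, is given in [OAI]. We do not use it.

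### 1.1 Sketch of the proof

As in [BCG], we attach a measure on $\tilde X$ to each point $y$ of a cover of $Y$, and define $F(y)$ as its barycentre. Our measure depends on $F$ itself. For $x\in\tilde X$ we deform a Dirac operator by the potential $s\exp_x^{-1}F$. Its index is a multiple of $\deg f$, so it has small eigenvalues, and the corresponding eigensections define a density $p(y,x)$. A fixed point argument produces $F$.

In the Lichnerowicz formula, the barycentre equation turns all the large terms into nonnegative ones. One of them records the curvature of $X$. As $s\to\infty$, the map $F$ looks, at scale $s^{-1/2}$ and near most points, like the gradient of a convex function. After averaging, its Hessian determinant is bounded below in terms of $\rho(y)=\int p(y,x)\,dx$. The definition of $\kappa$ then gives $\int\rho^{1+2/n}\le\int\rho$ up to a small error, and Hölder's inequality finishes the proof.

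The deformation is Witten's [Wi]. The use of twisted Dirac operators and of potentials in scalar curvature estimates follows [Ll] and [CZ]. No spin assumption is needed, because the twisting curvature disappears in the limit.

Section 2 reduces Theorem 1.2 and its corollaries to Theorem 1.5. Section 3 constructs the maps, Section 4 describes their limits, and Section 5 proves Theorem 1.5.

### 1.2 Cycles of lower dimension

For a locally symmetric target, one can ask the same question about any invariant form. Dupont [Du] conjectured that all such forms define bounded classes; see also [Mo]. This was known for characteristic classes, hence for Hermitian groups [Gr1], [HO], and in degrees close to the dimension [LW]. We know of no earlier proof of the general case.

**Theorem 1.6.** *Let $G$ be a connected semisimple Lie group with finite centre. The comparison map $H^*_{cb}(G;\mathbf R)\to H^*_c(G;\mathbf R)$ is onto.*

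Consequently, for each invariant $p$-form $\alpha$ on $G/K$ there is a constant $C$ such that $|\int_Yf^*\alpha|\le C\|Y\|$ for every closed oriented $p$-manifold $Y$ and every smooth map $f$ to a manifold covered by $G/K$. The proof, in Section 6, is independent of the rest of the paper.

## 2. Some properties of $\kappa$

Write $\mathcal K_v=-R(\cdot,v)v\ge0$. Let $k_x$ be the symmetric bilinear form on symmetric endomorphisms of $T_xX$ defined by
$$k_x(u\otimes u,v\otimes v)=\langle\mathcal K_vu,u\rangle .$$
It is nonnegative on pairs of nonnegative endomorphisms. By the definition of $\kappa$,
$$k_x(S,S)\ge n(n-1)\,\kappa(x)(\det S)^{2/n}\qquad\text{for all }S\ge0.\tag{1}$$

**Lemma 2.1.** *The function $\kappa$ is continuous. If $\kappa(x)=0$, there are subspaces $A\subset B\subset T_xX$ with $\dim A+\dim B>n$ and $\mathcal K_ab=0$ for all $a\in A$, $b\in B$.*

*Proof.* For a matrix $m$ with nonnegative entries, let $c(m)=\inf\sum m_{ij}\sigma_i\sigma_j$, taken over positive $\sigma_i$ with $\prod\sigma_i=1$. As an infimum, $c$ is upper semicontinuous. It is lower semicontinuous because nonnegative matrices near $m$ dominate $(1-\delta)m$ entrywise. Now $n(n-1)\kappa(x)$ is the minimum of $c(m)$ over orthonormal bases, where $m_{ij}=\langle\mathcal K_{e_i}e_j,e_j\rangle$. So $\kappa$ is continuous.

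For every permutation $\pi$ we have $c(m)\ge n(\prod_i m_{i\pi(i)})^{1/n}$. If $c(m)=0$, the Frobenius–König theorem therefore gives sets $I,J$ with $|I|+|J|>n$ and $m=0$ on $I\times J$. Then $k_x$ vanishes on the pair of orthogonal projections onto the spans of $(e_i)_{i\in I}$ and $(e_j)_{j\in J}$. By positivity, $\mathcal K_uv=0$ whenever $u$ lies in one span and $v$ in the other. Take for $A$ the intersection of the two spans and for $B$ their sum. ∎

*Proof of Theorem 1.2 from Theorem 1.5.* We use Gaifullin's theorem [Ga] that the seminorm defined by covers of the Tomei manifold is equivalent to the simplicial seminorm. It provides a closed smooth $n$-manifold $M_n$ and a constant $C_n$ with the following property. For every $X$ and $\delta>0$, there are a cover $Y\to M_n$ with finitely many sheets, say $q$, and a map $f:Y\to X$ such that
$$q\le C_n(\|X\|+\delta)\,|\deg f| .$$
Passing to a component, we may take $Y$ connected. Fix a metric on $M_n$ with $\mathrm{Scal}\ge-n(n-1)$ and lift it to $Y$. Theorem 1.5 gives $\int_X\kappa^{n/2}\le C_n\mathrm{vol}(M_n)(\|X\|+\delta)$. ∎

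*Proof of Corollary 1.3.* We may assume that $n$ is even. Let $(v_i)$ be any basis of $T_xX$ of unit volume, not necessarily orthogonal. The Chern–Gauss–Bonnet integrand is a dimensional multiple of
$$\sum_{\pi,\pi'}\mathrm{sgn}(\pi\pi')\prod_{i=1}^{n/2}R(v_{\pi(2i-1)},v_{\pi(2i)},v_{\pi'(2i-1)},v_{\pi'(2i)}),$$
since a change of basis multiplies this expression by the square of its determinant.

Put $S=\sum v_i\otimes v_i$. For the inner product that makes $(v_i)$ orthonormal, the $(0,4)$-tensor $R$ has nonpositive sectional curvatures and scalar curvature $-k_x(S,S)$. Its sectional curvatures, and by polarization all its components, are therefore bounded by $C_nk_x(S,S)$. Every $S>0$ of determinant one arises in this way. So the integrand is at most $C_n\kappa^{n/2}$ in absolute value, and Theorem 1.2 applies. ∎

*Proof of Corollary 1.4.* It suffices to exclude the subspaces of Lemma 2.1 at the given point. If they exist, $m=\dim B^\perp$ satisfies $m<\dim A$ and $m\le(n-1)/2$. For $a\in A$ the rank of $\mathcal K_a$ is at most $m$, which settles case 3.

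With $\Pi$ denoting orthogonal projections,
$$-\mathrm{tr}_A\mathrm{Ric}=k_x(\Pi_A,\Pi_{B^\perp})\le-\mathrm{tr}_{B^\perp}\mathrm{Ric}.$$
If $\mathrm{Ric}<0$, then $m\ge1$ and some ratio of eigenvalues is at least $\frac{m+1}m\ge\frac{n+1}{n-1}$. This settles case 1.

In case 2, counting dimensions gives $0\ne a\in A$ with $Ja\in B$. For any $v$, the bivector $v\wedge Ja-a\wedge Jv$ is anti-invariant under $J$, so it lies in the kernel of the curvature operator. The unnormalized curvature of $(a+tv)\wedge(Ja-tJv)$ is therefore $-2t^2\beta+O(t^4)$, where $\beta$ is the bisectional curvature of $a$ and $v$. Hence $\beta\ge0$. But $\beta=-\langle\mathcal K_av,v\rangle-\langle\mathcal K_aJv,Jv\rangle$. So $\mathcal K_a=0$, contradicting $\mathrm{Ric}<0$. ∎

## 3. The natural maps

We now prove Theorem 1.5, and assume $\deg f\neq0$. Let $\Gamma=\pi_1X$, and let $\hat Y\to Y$ be the pull-back of $\tilde X\to X$ by $f$. Maps homotopic to $f$ lift to equivariant maps $\hat Y\to\tilde X$. These are proper and have degree $\deg f$.

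Write a linear map between Euclidean $n$-spaces as $A=SU$, with $U$ an isometry and $S\ge0$ acting on the target. Put $N(A)=\mathrm{tr}\,S$; this is the trace norm. Expanding in an eigenbasis of $S$ gives, for any linear map $G$,
$$N(GA)\le\tfrac12\mathrm{tr}\big(S(\mathrm{Id}+G^*G)\big).\tag{2}$$

Fix $\varepsilon>0$ and a smooth equivariant map $f_0$ such that
$$\int_YN(df_0)\le\int_YN(dF)+\varepsilon\quad\text{for every smooth equivariant }F.\tag{3}$$
Constants $C$ may depend on $g$, $g_0$ and $f_0$.

For $x,z\in\tilde X$, let $\xi_x(z)=-\exp_z^{-1}x$ and $H_x(z)$ be the gradient and Hessian of $\frac12d(x,\cdot)^2$. Let $G_x(z)$ be the differential of $\exp_x^{-1}$ at $z$, and put
$$Q_x=H_x-\tfrac12(\mathrm{Id}+G_x^*G_x).$$
Writing $\xi=\xi_x(z)$, the Jacobi equation gives
$$\|G_x\|\le1,\qquad Q_x\ge H_x-\mathrm{Id}\ge0,\qquad\|H_x-\mathrm{Id}\|\le C\min(|\xi|,|\xi|^2).\tag{4}$$
Up to $O(|\xi|^3)$ we have $H_x=\mathrm{Id}+\frac13\mathcal K_\xi$ and $G_x^*G_x=\mathrm{Id}-\frac13\mathcal K_\xi$. Hence
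$$Q_x=\tfrac12\mathcal K_\xi+O(|\xi|^3).\tag{5}$$
The derivatives of $\xi_x$ and $\exp_x^{-1}$ of any fixed order grow at most exponentially in $|\xi|$.

### 3.1 Construction

Fix $s\ge1$ and a continuous function $w$ on $X$ with $0\le w\le\kappa^{n/2}$. To a continuous equivariant map $F$ we associate another one, $\mathcal T_wF$, in four steps.

**Step 1.** For $x\in\tilde X$, consider the bundle $E=\Lambda(T\hat Y\oplus T_x\tilde X)$ over $\hat Y$, where the second summand is trivial. Put $c(v)=v\wedge-\,\iota_v$ for $v\in T\hat Y$, and $\hat c(u)=u\wedge+\,\iota_u$ for $u\in T_x\tilde X$. These two Clifford actions anticommute. The operator $D=\sum c(e_i)\nabla_i$ satisfies
$$D^2=\nabla^*\nabla+\tfrac14\mathrm{Scal}_g+\mathcal F,\qquad\mathcal F=\sum_{i<j}c(e_i)c(e_j)\mathcal F_{ij},$$
where the $\mathcal F_{ij}$ are bounded and commute with $c$ and $\hat c$ [BGV, Theorem 3.52].

For a linear map $A:T_y\hat Y\to T_x\tilde X$, put $L(A)=\sum c(e_i)\hat c(Ae_i)$. If $A=SU$ and $SUe_i=\sigma_iUe_i$, then
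$$L(A)=\sum\sigma_iL_i,\qquad L_i=c(e_i)\hat c(Ue_i).$$
The $L_i$ are commuting symmetric involutions, so $N(A)+L(A)\ge0$. If $A$ is invertible, the kernel of $N(A)+L(A)$ is their common $(-1)$-eigenspace
$$E_U=\{\psi:\ \hat c(Uv)\psi=c(v)\psi\ \text{ for all }v\}.$$
The operators $c(e_i)$ and $\hat c(Ue_i)$ anticommute with $L_i$ and commute with the other $L_j$. It follows that $\dim E_U=2^n$, and that for $\psi\in E_U$,
$$\langle c(v)\hat c(u)\psi,\psi\rangle=-\langle Uv,u\rangle|\psi|^2,\qquad\langle\mathcal F\psi,\psi\rangle=0.\tag{6}$$

**Step 2.** Put $B_x=D+s\,\hat c(\exp_x^{-1}F)$. If $F$ is smooth and $\xi=\xi_x(F(y))$, then
$$B_x^2=\nabla^*\nabla+\tfrac14\mathrm{Scal}_g+\mathcal F+s^2|\xi|^2+sL(G_x\,dF).\tag{7}$$
Since $|\xi|$ is proper and $dF$ is bounded, $B_x$ is self-adjoint with compact resolvent. The same holds for continuous $F$, because $B_x$ differs from the operator of $f_0$ by at most $s\sup d(F,f_0)$ in norm.

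Grade $E$ by $\prod(-L_i)$, computed with any orientation preserving $U$. Then $B_x$ is odd, and its index depends neither on $F$ nor on $s>0$. To compute the index, perturb the potential on a compact set so that its zeros are nondegenerate, and let $s\to\infty$. By Witten's localization [Wi], [Zh], each zero contributes the kernel of a harmonic oscillator. This kernel is a Gaussian times $E_U$, where $U$ is the polar part of the differential at the zero, and its grading is $\det U$. The index is thus $2^n\deg f$, and
$$\dim\ker B_x\ge2^n|\deg f|.$$

**Step 3.** Fix a continuous function $\phi:\mathbf R\to[0,1]$ supported in $[-s^{-1/2},s^{-1/2}]$, with $\phi(0)=1$. Let $\psi_{\alpha,x}$ be an orthonormal eigenbasis of $B_x$, with eigenvalues $\mu_\alpha$, chosen measurably in $x$. Put
$$m_\alpha=2^n|\deg f|\,\frac{\phi(\mu_\alpha)}{\sum_\beta\phi(\mu_\beta)},\qquad p(y,x)=2^{-n}w(x)\sum_\alpha m_\alpha|\psi_{\alpha,x}(y)|^2 .$$
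By Step 2, $0\le m_\alpha\le1$. For an expression $\mathcal Q$ quadratic in $\psi$, write
$$[\mathcal Q(\psi)]=2^{-n}\int_{\tilde X}w(x)\sum_\alpha m_\alpha\mathcal Q(\psi_{\alpha,x})\,dx .$$
Put $\rho=[|\psi|^2]=\int p\,dx$. The function $p$ is invariant under the diagonal action of $\Gamma$. So $\rho$ descends to $Y$, and unfolding gives
$$\int_Y\rho=|\deg f|\int_Xw=:V.\tag{8}$$

**Step 4.** Let $\mathcal T_wF(y)$ be the barycentre of the measure $\nu_y=s\,p(y,x)\,dx+\delta_{f_0(y)}$, that is, the unique zero of $z\mapsto\int\xi_x(z)\,d\nu_y(x)$. Lemma 3.1 below shows that all the integrals converge. Since $H_x\ge\mathrm{Id}$, every $z\in\tilde X$ satisfies
$$d(\mathcal T_wF(y),z)\le\frac{|\int\xi_x(z)\,d\nu_y(x)|}{1+s\rho(y)}.\tag{9}$$

We call a fixed point of $\mathcal T_w$ a *natural map*.

### 3.2 Two technical lemmas

**Lemma 3.1.** *Suppose $\sup d(F,f_0)\le M$. Let $\psi$ be a unit eigensection of $B_x$ with eigenvalue in $[-1,1]$, and put $\ell(y)=d(x,f_0(y))$. For every $\lambda>0$,*
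$$\|\psi\|_{C^{1/2}(B(y,1))}\le C_{\lambda,s}\,(1+M+\ell(y))^{n+1}e^{-\lambda(\ell(y)-M)_+}.$$

*Proof.* Let $B^0$ be the operator associated with $f_0$. By (7), $s\|\ell u\|_2\le\|B^0u\|_2+C_s\|u\|_2$. Apply this to $u=e^{\lambda\min(\ell,R)}\psi$. Since $\|B^0-B_x\|\le sM$, we obtain $\|\ell u\|_2\le M'\|u\|_2$ with $M'=M+C_{\lambda,s}$. Hence
$$\int_{\ell\ge M'+1}|u|^2\le M'^2\int_{\ell\le M'}|u|^2\le M'^2e^{2\lambda M'}.$$
Letting $R\to\infty$ gives $\|\psi\|_{L^2(B(y,2))}\le C_{\lambda,s}(1+M)e^{-\lambda(\ell(y)-M)_+}$. Finally, $|D\psi|\le s(1+M+\ell)|\psi|$. Elliptic estimates on balls of radius $(1+M+\ell(y))^{-1}$ give the claim. ∎

By this lemma and (9), $\mathcal T_w$ sends bounded sets of maps to sets bounded in $C^{1/2}$. Suppose a natural map is of class $C^{j,1/2}$. Schauder estimates then bound the eigensections in $C^{j+1,1/2}$, with decay faster than any exponential in $\ell$. The implicit function theorem shows that the map is $C^{j+1,1/2}$. So natural maps are smooth, and we may differentiate under the integral sign.

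Let $F$ be a natural map. Write $dF=SU$, with $U$ measurable. Put $\zeta(y)=\xi_{f_0(y)}(F(y))$ and $H_0=H_{f_0(y)}(F(y))$. Then $\nabla\zeta=H_0\,dF-G_0\,df_0$ with $\|G_0\|\le1$. The barycentre equation and its derivative read
$$s\int\xi\,p\,dx+\zeta=0,\tag{10}$$
$$\Big(s\int H_x\,p\,dx+H_0\Big)dF-G_0\,df_0=-s\int\xi\otimes d_yp\;dx.\tag{11}$$

Put $\eta_i\psi=\nabla_i\psi+s\langle\xi,Ue_i\rangle\psi$, and define
$$e=\Big[\sum_i|\eta_i\psi|^2\Big],\qquad a=s\big[\langle(N(G_xdF)+L(G_xdF))\psi,\psi\rangle\big],$$
$$b=s\int\mathrm{tr}(SQ_x)\,p\,dx,\qquad\tau=[\langle\mathcal F\psi,\psi\rangle].$$
The functions $e,a,b$ are nonnegative, and $|\tau|\le C\rho$.

**Lemma 3.2.** *With $\Delta=\mathrm{div}\,\nabla$, a natural map satisfies*
$$\tfrac12\Delta\rho\ \ge\ e+a+b+\tau+\tfrac14\rho\,\mathrm{Scal}_g+\mathrm{tr}(H_0S)-N(df_0)-\rho/s.\tag{12}$$
*In particular $\rho\le\bar\rho$, where $\bar\rho$ is independent of $s$, $w$ and $F$.*

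*Proof.* Completing the square gives
$$|\nabla\psi|^2+s^2|\xi|^2|\psi|^2=\sum_i|\eta_i\psi|^2-s\sum_i\langle\xi,Ue_i\rangle\,\partial_i|\psi|^2 .$$
The eigenvalues that occur satisfy $\mu_\alpha^2\le1/s$. So (7) yields
$$\tfrac12\Delta\rho\ge e+a+\tau+\tfrac14\rho\,\mathrm{Scal}_g-\frac\rho s-s\int N(G_xdF)\,p\,dx-s\int\sum_i\langle\xi,Ue_i\rangle\,\partial_ip\;dx .$$
Pair (11) with $U$. This shows that the last term, including its sign, is at least
$$s\int\mathrm{tr}(H_xS)\,p\,dx+\mathrm{tr}(H_0S)-N(df_0).$$
By (2), $\mathrm{tr}(H_xS)-N(G_xdF)\ge\mathrm{tr}(SQ_x)$. This proves (12). Note that $U$ is never differentiated.

In particular $\Delta\rho\ge-C(\rho+1)$. The mean value inequality and (8) give the bound on $\rho$. ∎

### 3.3 Existence and a priori control

**Proposition 3.3.** *For every $s\ge1$ there is a natural map with $w=\kappa^{n/2}$.*

*Proof.* Using the exponential map, identify continuous equivariant maps with the Banach space of continuous sections of $f_0^*TX$ over $Y$. Consider $\mathcal T_{tw}$ for $0\le t\le1$. We have $\mathcal T_0F=f_0$ for all $F$, and we saw that bounded sets have relatively compact images.

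If $F_j\to F$ uniformly, the operators $\phi(B_x)$ converge in norm and have bounded rank. They therefore converge in trace norm, and the densities $p(\cdot,x)$ converge in $L^1$. Together with Lemma 3.1 and (9), this shows that $(t,F)\mapsto\mathcal T_{tw}F$ is continuous.

By the Leray–Schauder theorem, it remains to bound $M=\sup d(F,f_0)$ over all fixed points. Put $\theta=s\bar\rho/(1+s\bar\rho)<1$, and choose $\theta'>1$ with $\theta\theta'<1$. By (9),
$$d(F(y),f_0(y))\le\frac{s\int d(x,f_0(y))\,p\,dx}{1+s\rho}.$$
The region $d(x,f_0(y))\le\theta'M$ contributes at most $\theta\theta'M$. The volume growth of $\tilde X$ is at most exponential, so Lemma 3.1 with $\lambda$ large bounds the remaining contribution independently of $M$. Thus $M\le\theta\theta'M+C_s$. ∎

From now on $w=\kappa^{n/2}$, and we fix a natural map for each $s$. Put
$$\Sigma=2s\int\xi\otimes\xi\;p\,dx,\qquad W=1+e+a+b+\mathrm{tr}\,S+\mathrm{tr}\,\Sigma+|\nabla\rho|^2+|\zeta|^2 .$$

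**Lemma 3.4.** *With $C$ independent of $s$,*
$$\int_Y4(b+\tau)\le n(n-1)V+4\varepsilon+4V/s,\tag{13}$$
$$\int_YW\le C,\qquad|\rho S-\Sigma|\le Cs^{-1/2}W^2.\tag{14}$$

*Proof.* Integrate (12), and use (3) and $\mathrm{tr}(H_0S)\ge\mathrm{tr}\,S=N(dF)$. This gives (13), and also bounds the integrals of $e$, $a$, $b$ and $\mathrm{tr}(H_0S)$. Multiplying $\Delta\rho\ge-C$ by $\rho$ bounds $\int|\nabla\rho|^2$. By (10),
$$\tfrac12\partial_i\rho=[\langle\eta_i\psi,\psi\rangle]+\langle\zeta,Ue_i\rangle,$$
so $\int|\zeta|^2$ is bounded too.

Next, rewrite (11) as
$$\Big(\int H_xp\,dx+\frac{H_0}s\Big)SU=\Sigma U+\frac{G_0\,df_0}s-2[\xi\otimes\langle\eta\psi,\psi\rangle].\tag{15}$$
The last term is $O(\sqrt{e\,\mathrm{tr}\Sigma/s})$. Pairing with $U$ and using $H_x-\mathrm{Id}\le Q_x$ gives
$$\mathrm{tr}\,\Sigma\le2\rho\,\mathrm{tr}\,S+\frac Cs\big(1+e+b+\mathrm{tr}(H_0S)\big).$$
Hence $\int W\le C$. Finally, (4) gives $\int\|H_x-\mathrm{Id}\|\,p\,dx\le C\,\mathrm{tr}\Sigma/s$ and $\|H_0\|\le C(1+|\zeta|)$. Inserting these bounds in (15) proves the last assertion. ∎

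## 4. A limit map at small scale

Put $r=(2s)^{-1/2}$. We write $\mathrm{avg}_A$ for the mean value over $A$, and $B_R$ for the Euclidean ball of radius $R$.

**Proposition 4.1.** *Let $s\to\infty$ along a sequence, and let $y_s$ be points with $\mathrm{avg}_{B(y_s,t)}W\le M$ for all $t\le1$. After extraction, there is $\rho_0\in[0,\bar\rho]$ such that $\mathrm{avg}_{B(y_s,Rr)}|\rho-\rho_0|\to0$ for every $R$.*

*If $\rho_0>0$, there are also a point $z\in X$, an isometry $T_zX\simeq\mathbf R^n$, and a measure $q$ on $\mathbf R^n$ with the following properties. The function $\Phi(y)=\log\int e^{x\cdot y}q(dx)$ is finite on $\mathbf R^n$, and for every $R$:*

1. $\rho_0\big(\int_{\mathbf R^n}e^{x\cdot y-\Phi(y)}dy\big)\,q(dx)\le w(z)\,dx$;
2. $\mathrm{avg}_{B_R}\Delta\Phi\le M$;
3. $\liminf\,\mathrm{avg}_{B(y_s,Rr)}4(b+\tau)\ge\rho_0\,\mathrm{avg}_{B_R}k_z(D^2\Phi,D^2\Phi)$.

*Proof.* **Rescaling.** By the Poincaré inequality there are points $z_s\in\tilde X$ with $\mathrm{avg}_{B(y_s,r)}d(F,z_s)\le CMr$. Choose orthonormal frames at $y_s$ and $z_s$. After extraction they converge modulo $\Gamma$, and we let $z\in X$ be the limit of $z_s$.

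Use normal coordinates at these points, dilated by $1/r$, and call them again $y$ and $x$. Trivialize the bundles by radial parallel transport. Multiply the eigensections by $r^{n/2}$, and absorb the Jacobian of $\exp_{z_s}$ into the weight $w$. This Jacobian tends to $1$ on bounded sets. The new density $p_s$ satisfies $\int p_s\,dx=\rho$, and $\int_{B_R}p_s\,dy\le C$ for bounded $x$ and large $s$.

The rescaled maps $F_s$ are bounded in $W^{1,1}_{loc}$, and the rescaled gradient of $\rho$ tends to $0$ in $L^2_{loc}$. After extraction, $F_s\to F_\infty$ and $\rho\to\rho_0$ in $L^1_{loc}$ and almost everywhere, with $\rho_0$ constant. Assume from now on that $\rho_0>0$.

We have $|F_s-x|\le|\xi|/r\le|F_s|+|x|$. When $F_s$ and $x$ are bounded, $\xi/r=F_s-x+o(1)$. View the family $(\psi_{\alpha,x}(y))_{\alpha,\,|x|\le T}$ as a single vector $\psi(y)$ in the weighted $L^2$ space $\mathcal H_T$ defined by $[\,\cdot\,]$. Its squared norm is at most $\bar\rho$. Since $sr^2=\frac12$ and $r^2e\to0$ in $L^1_{loc}$, the definition of $\eta_i$ gives
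$$\partial_i\psi=-\tfrac12\langle F_\infty(y)-x,U_s(y)e_i\rangle\,\psi+o(1)\quad\text{in }L^1(B_R;\mathcal H_T).\tag{16}$$

For $\varphi\in C_c(\mathbf R^n)$, put $\Theta_s(y,\varphi)=[\varphi(x)\,\psi\otimes\psi]$. By (16) these matrix-valued functions are bounded in $W^{1,1}_{loc}$. After a diagonal extraction, for almost every $y$ the measures $\Theta_s(y,dx)$ converge vaguely to a measure $\Theta(y,dx)$ with values in nonnegative matrices. Let $p(y,dx)$ be its trace.

**The limit is nondegenerate.** Cut a fixed cube in the $y$ variable into cubes of side $t$, and replace $p_s$ by its $y$-average on each of them. By (16) and the Poincaré inequality, this changes $p_s$ by $O(t)$ in $L^1(dy\,dx)$ over $|x|\le T$. The averaged density is at most $Ct^{-n}$. Letting $s\to\infty$ and then $t\to0$ shows that $p(y,dx)\,dy$ is absolutely continuous. So $p(y,\cdot)$ is absolutely continuous for almost every $y$.

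Call a subsequence *admissible at $y$* if $W(y)$ is bounded along it and $S_s(y)$ and $U_s(y)$ converge, say to $S'$ and $U'$. By Fatou's lemma, admissible subsequences exist at almost every $y$. Along one of them, the second moments of $p_s(y,\cdot)$ about $F_s(y)$ are bounded by $\mathrm{tr}\,\Sigma\le W$. Hence $p(y,\cdot)$ has mass $\rho_0$. Its mean is $F_\infty(y)$, since (10) gives $\int(\xi/r)\,p_s\,dx=-2r\zeta\to0$. By (14) and absolute continuity,
$$S'\ge\mathrm{Cov}\big(p(y,\cdot)/\rho_0\big)>0.\tag{17}$$

**The polar part becomes constant.** Along an admissible subsequence, $a/s\to0$, and $G_x\to\mathrm{Id}$ for bounded $x$. Since $S'>0$, the matrices $\Theta(y,\cdot)$ have range in $E_{U'}$. By (6),
$$\mathrm{tr}\big(c(v)\hat c(u)\,\Theta(y,dx)\big)=-\langle U'v,u\rangle\,p(y,dx),\qquad\tau(y)\to0.\tag{18}$$
So $U'=:U(y)$ does not depend on the subsequence. The sets $\{W>\Lambda\}\cap B_R$ have measure $O(1/\Lambda)$ uniformly in $s$, and it follows that $U_s\to U$ locally in measure. We can now pass to the limit in (16):
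$$\partial_i\Theta(y,\varphi)=-\int\langle F_\infty(y)-x,U(y)e_i\rangle\,\varphi(x)\,\Theta(y,dx).\tag{19}$$

Take the trace against $c(v)\hat c(u)$ and let $\varphi\uparrow1$, which the bound on second moments allows. By (18), and because $F_\infty(y)$ is the mean of $p(y,\cdot)$, the right side tends to $0$. Hence $U$ is constant. We rotate the $y$ coordinates so that $U=\mathrm{Id}$.

**The potential.** For $\varphi\ge0$, put $u_\varphi(y)=\int\varphi(x)e^{-x\cdot y}p(y,dx)$. By (19), $\nabla u_\varphi=-u_\varphi F_\infty$. If $u_\varphi\not\equiv0$, the functions $\log(u_\varphi+\delta)$ stay bounded in $W^{1,1}_{loc}$ as $\delta\to0$. So $u_\varphi>0$ almost everywhere and $\nabla\log u_\varphi=-F_\infty$.

Thus $F_\infty=\nabla\Phi$ for some $\Phi$, and each $u_\varphi e^\Phi$ is constant. In other words,
$$p(y,dx)=\rho_0\,e^{x\cdot y-\Phi(y)}q(dx)$$
for a measure $q$. Taking total masses gives $e^\Phi=\int e^{x\cdot y}q(dx)$ almost everywhere. By convexity this integral is finite everywhere. So $\Phi$ is smooth, and $D^2\Phi$ is the covariance in (17). Assertion 2 follows from (17) and Fatou's lemma.

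**Assertion 1.** Put $h(y,x)=e^{(x\cdot y-\Phi(y))/2}$. By (16), $\nabla_y(\psi/h)\to0$ in $L^1(B_R;\mathcal H_T)$. By the Poincaré inequality, $\psi/h$ differs from its $y$-mean by $o(1)$ in $L^1$. Since $\psi$ is bounded in $\mathcal H_T$, the same holds in $L^2$. The component of $\psi$ orthogonal to $E_U$ also tends to $0$ in $L^2$.

Therefore, up to $o(1)$ in $L^2(B_R;\mathcal H_T)$, we may replace each $\psi_{\alpha,x}$ by its orthogonal projection onto the $2^n$-dimensional subspace $h(\cdot,x)E_U$ of $L^2(B_R)$. For fixed $x$, the $\psi_{\alpha,x}$ are orthonormal on $\hat Y$ and $m_\alpha\le1$. By Bessel's inequality, the squared norms of the projections, weighted by $m_\alpha$, sum to at most $2^n+o(1)$. Multiplying by $2^{-n}w$ and passing to the limit gives
$$\int_{B_R}p(y,dx)\,dy\le w(z)\,dx .$$
Now let $R\to\infty$.

**Assertion 3.** By (5), $4sQ_x\to\mathcal K_{F_\infty(y)-x}$ for bounded $x$. Since $Q_x\ge0$ for all $x$, along an admissible subsequence we get
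$$\liminf4b\ge\rho_0\,k_z(S',D^2\Phi)\ge\rho_0\,k_z(D^2\Phi,D^2\Phi).$$
With (18), this shows that for every $\delta>0$ and almost every $y$,
$$\liminf(4b+4\tau+\delta W)\ge\rho_0\,k_z(D^2\Phi,D^2\Phi)$$
along the whole sequence. Apply Fatou's lemma and let $\delta\to0$. ∎

The next lemma combines assertion 1 with (1). It uses the divergence structure of the minors of a Hessian, as in the theory of Hessian measures [TW].

**Lemma 4.2.** *Let $(\rho_j,z_j,q_j,\Phi_j)$ satisfy assertions 1 and 2 with the same $M$. If $\rho_j\to\rho_\infty>0$ and $R_j\to\infty$, then*
$$\liminf\,\mathrm{avg}_{B_{R_j}}k_{z_j}(D^2\Phi_j,D^2\Phi_j)\ge n(n-1)\,\rho_\infty^{2/n}.$$

*Proof.* We may assume that $z_j\to z$ and that the forms $k_{z_j}$ on $\mathbf R^n$ converge to $k=k_z$. Put $u_j(y)=R_j^{-2}\Phi_j(R_jy)$. These functions are convex, and $\int_{B_1}\Delta u_j$ is bounded. After subtracting affine functions and extracting, $u_j\to u$ locally uniformly in $B_1$ and $\nabla u_j\to\nabla u$ in $L^1$. By Alexandrov's theorem, $\nabla u$ has a derivative $T(y)\ge0$ at almost every $y$.

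The rescaled conditional law of $x$ has mean $\nabla u_j(y)$ and variance $R_j^{-2}\Delta u_j(y)$, which tends to $0$ in $L^1$. So assertion 1 gives
$$(\nabla u)_*(\rho_\infty\,dy|_{B_1})\le w(z)\,dx .$$
Apply this to small balls around a point of differentiability. We obtain $w(z)\det T\ge\rho_\infty$ almost everywhere. Since $w=\kappa^{n/2}$, inequality (1) gives
$$k(T,T)\ge n(n-1)\rho_\infty^{2/n}\quad\text{almost everywhere}.\tag{20}$$

For a smooth function $v$, the tensor $k(\cdot,D^2v)$ is divergence free, by the skew symmetries of the curvature tensor. Hence, for $\varphi\in C_c^\infty$,
$$\int\varphi\,k(D^2v,D^2v)=\int v\,k(D^2\varphi,D^2v).$$
The right side makes sense for convex $v$, and is continuous under locally uniform convergence. So the measures $k_{z_j}(D^2u_j,D^2u_j)\,dy$ converge to the nonnegative measure $\mu$ given by $\mu(\varphi)=\int u\,k(D^2\varphi,D^2u)$.

At almost every $y$, the quadratic rescalings of $u$ converge locally uniformly to the quadratic form with Hessian $T(y)$. The same continuity shows that the density of $\mu$ at $y$ is $k(T,T)$. Thus $\mu(B_1)\ge\int_{B_1}k(T,T)$, and (20) concludes the proof. ∎

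## 5. The volume inequality

**Proposition 5.1.** *The functions $\mathcal G_s=4(b+\tau)-n(n-1)\rho^{1+2/n}$ satisfy $\liminf_{s\to\infty}\int_Y\mathcal G_s\ge0$.*

*Proof.* We have $\mathcal G_s\ge-C$ and $\int|\mathcal G_s|\le C$. Fix $M,\delta>0$. Let $Y_{s,M}$ be the set of $y$ such that $\mathrm{avg}_{B(y,t)}W\le M$ for all $t\le1$. By (14) and the maximal inequality, its complement has volume at most $C/M$.

We claim that there is $R$ such that, for all large $s$,
$$\mathrm{avg}_{B(y,Rr)}\mathcal G_s\ge-\delta\qquad\text{for all }y\in Y_{s,M}.$$
Suppose not. For each integer $j$, apply Proposition 4.1 to a sequence violating the claim with $R=j$. The limit $\rho_j$ is positive, because $b\ge0$ and $|\tau|\le C\rho$. Assertion 3 gives
$$\rho_j\,\mathrm{avg}_{B_j}k_{z_j}(D^2\Phi_j,D^2\Phi_j)\le n(n-1)\rho_j^{1+2/n}-\delta .$$
In particular the $\rho_j$ are bounded away from $0$. A convergent subsequence contradicts Lemma 4.2, and the claim follows.

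Integrating in $y$ and using Fubini's theorem gives
$$\liminf\int_Y\mathcal G_s\ge-\delta\,\mathrm{vol}_g(Y)-C/M .$$
Let $\delta\to0$ and $M\to\infty$. ∎

*End of the proof of Theorem 1.5.* By (8) and Hölder's inequality,
$$\int_Y\rho^{1+2/n}\ge V^{1+2/n}\,\mathrm{vol}_g(Y)^{-2/n}.$$
Proposition 5.1 and (13) therefore give
$$V^{1+2/n}\,\mathrm{vol}_g(Y)^{-2/n}\le V+\frac{4\varepsilon}{n(n-1)} .$$
The number $V=|\deg f|\int_X\kappa^{n/2}$ does not depend on $\varepsilon$. Letting $\varepsilon\to0$ gives $V\le\mathrm{vol}_g(Y)$. ∎

## 6. The invariant forms are bounded

Let $\mathcal P_N$ be the cone of positive definite Hermitian $N\times N$ matrices. For odd $p\ge3$, it carries the closed $GL_N(\mathbf C)$-invariant form $\beta_p=\mathrm{tr}\big((h^{-1}dh)^p\big)$. As in [Sa], we use the affine simplices of this cone.

**Proposition 6.1.** *The integral of $\beta_p$ over an affine $p$-simplex in $\mathcal P_N$ is bounded in terms of $N$ and $p$ only.*

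*Proof.* Put
$$T(A_1,\dots,A_p)=\sum_\pi\mathrm{sgn}(\pi)\,\mathrm{tr}(A_{\pi(1)}\cdots A_{\pi(p)}).$$
An alternating trace of positive even length vanishes. So $T=0$ when one of its arguments is $\mathrm{Id}$. In particular, the pull-back of $\beta_p$ does not change when $h$ is multiplied by a positive function.

For a simplex with vertices $h_0,\dots,h_p$, we may therefore use the parametrization $h(t)=\sum e^{t_i}h_i$, with $t_0=0$ and $t\in\mathbf R^p$. The matrices
$$A_i=e^{t_i}h^{-1/2}h_ih^{-1/2}$$
are positive and sum to $\mathrm{Id}$. The pull-back of $\beta_p$ is $T(A_1,\dots,A_p)\,dt$. The value of $|T|$ is the same whichever of $A_0,\dots,A_p$ is omitted.

Give the complete graph on $\{0,\dots,p\}$ the weights
$$w_{ij}=\mathrm{tr}(A_iA_j)=\|A_i^{1/2}A_j^{1/2}\|_{HS}^2 .$$
Omit an endpoint of a heaviest edge. Each term of $T$ is then bounded by the product of the $\sqrt{w_{ij}}$ along a cycle through the other $p$ vertices. Replacing one edge of this cycle by the heaviest edge gives a spanning tree, and does not decrease the product. Hence
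$$|T|\le p!\Big(\sum_{\text{trees}}\ \prod_{\text{edges}}w_{ij}\Big)^{1/2}.$$

The Hessian of $\Psi(t)=\log\det h(t)$ has entries $\delta_{ij}\mathrm{tr}A_i-\mathrm{tr}(A_iA_j)$. It is the reduced Laplacian of our weighted graph. By Kirchhoff's theorem,
$$|T|\le p!\sqrt{\det D^2\Psi}.$$

By the Cauchy–Binet formula, $\det h(t)=\sum c_\nu e^{\nu\cdot t}$ with $c_\nu\ge0$, where $\nu$ ranges over $\{0,\dots,N\}^p$. So $D^2\Psi$ is the covariance matrix of the probability $\pi_\nu=c_\nu e^{\nu\cdot t-\Psi}$. A second use of Cauchy–Binet gives
$$\det D^2\Psi=\sum_{\{\nu_0,\dots,\nu_p\}}\pi_{\nu_0}\cdots\pi_{\nu_p}\,\det(\nu_1-\nu_0,\dots,\nu_p-\nu_0)^2 .$$

Bound the square root of this sum by the sum of the square roots. In each nonzero term, change variables to $u_i=\log(\pi_{\nu_i}/\pi_{\nu_0})$. The Jacobian cancels the determinant, and the integral of the term is at most
$$\int_{\mathbf R^p}\frac{e^{(u_1+\dots+u_p)/2}}{(1+\sum e^{u_i})^{(p+1)/2}}\,du<\infty .$$
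The number of terms is bounded in terms of $N$ and $p$. ∎

*Proof of Theorem 1.6.* Finite central subgroups and compact factors affect neither cohomology. So we may assume that $G$ has no compact factor and lies in its simply connected complexification. Let $G_u$ be the compact real form and $\theta$ the Cartan involution. By van Est's theorem, $H_c^*(G)$ is the algebra of invariant forms on $G/K$. With complex coefficients, this algebra is identified with $H^*(G_u/K)$.

We use the classical description of the latter [GHV]. The pull-back by $\varpi:G_u\to G_u/K$ maps it onto the exterior algebra of a space $P$ of primitive classes. The kernel is the ideal generated by the characteristic classes of positive degree of the $K$-bundle $\varpi$. So $H^*(G_u/K)$ is generated by the characteristic classes together with any lifts of $P$. The characteristic classes are bounded [Gr1], [HO], and bounded classes form a subalgebra. It remains to find bounded lifts of $P$.

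The involution $\theta$ acts by $-1$ on the odd cohomology of $G_u/K$, hence on $P$. Let $j:G_u/K\to G_u$ be the map $gK\mapsto g\,\theta(g)^{-1}$. For $u\in P$, primitivity gives
$$\varpi^*j^*u=u-\theta^*u=2u,$$
so $\frac12j^*u$ lifts $u$.

Traces of powers in representations span the invariant polynomials. By transgression, the primitive classes of $G_u$ are therefore spanned by the forms $\mathrm{tr}((\varrho^{-1}d\varrho)^p)$, where $\varrho$ is a unitary representation and $p\ge3$ is odd. At the base point, the pull-back of such a form by $j$ is a constant multiple of $T(\varrho(v_1),\dots,\varrho(v_p))$. The corresponding form on $G/K$ is thus a multiple of the pull-back of $\beta_p$ by $gK\mapsto\varrho(g)\varrho(g)^*$.

Its class is represented by the continuous cocycle that integrates $\beta_p$ over the affine simplex with vertices $\varrho(g_i)\varrho(g_i)^*$. By Proposition 6.1, this cocycle is bounded. ∎
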